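\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathpazo}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\lcap}{cap}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\KL}{KL}

\title{Determinant Maximization: An $e^{4d/3}$-Approximation for All Matroids\\ and Hardness up to $e^{d}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

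\begin{document}
\maketitle

\begin{abstract}
Given vectors $v_1,\ldots,v_n\in\R^d$ and a matroid of rank $r\ge d$ on $[n]$, determinant maximization asks for a basis $S$ that makes $\det(\sum_{i\in S}v_iv_i^\top)$ as large as possible. We give a randomized polynomial-time $e^{4d/3}$-approximation for every matroid. The best previous factor was $e^{2d+o(d)}$~\cite{BLSX26}.

We also prove that, for every $\eps>0$, approximation within $e^{(1-\eps)d}$ is NP-hard, even when any $d$ vectors may be chosen. Hence Nikolov's algorithms for the maximum subdeterminant and the largest simplex~\cite{Nik15} have the optimal exponent, and $e$ is the optimal base for matroids given by a rational representation. For arbitrary matroids, a gap between $e^d$ and $e^{4d/3}$ remains.
\end{abstract}

\section{Introduction}

The input to determinant maximization is a list of vectors $v_1,\ldots,v_n\in\Q^d$ and an independence oracle for a matroid $\M$ of rank $r\ge d$ on $[n]$. Let $V_S$ be the matrix with columns $v_i$, $i\in S$. We seek a basis whose value is close to
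\[
\OPT=\max\{\det(V_SV_S^\top): S\text{ is a basis of }\M\}.
\]

Brown, Laddha, Pittu and Singh~\cite{BLPS22} gave a $d^{O(d)}$-approximation. Bansal, Li, Singh and Xu~\cite{BLSX26} recently obtained the factor $e^{14d+\eps}$ deterministically. They also observed~\cite[Remark~1.4]{BLSX26} that the counting algorithm of Chen and Liu~\cite{CL26} yields a randomized $e^{2d+o(d)}$-approximation. Approximation within $e^{cd}$ is NP-hard for some $c>0$~\cite{CMI13,DEFM15}, so what is left is to find the constant in the exponent. This constant determines the approximation ratio for the homogeneous objective $\det^{1/d}$. Two special cases will be relevant.

\paragraph{Largest simplex.} Finding a simplex of maximum volume in the convex hull of $n$ points in $\R^d$ reduces, after guessing one vertex, to the uniform matroid of rank $d$. Nikolov~\cite{Nik15} approximates the volume within $e^{d/2+o(d)}$.

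\paragraph{Experimental design.} If each $v_i$ is a possible linear measurement, then $V_SV_S^\top$ is the information matrix of the experiment $S$. A $D$-optimal design maximizes its determinant over all choices of $r$ measurements, with or without repetitions. Other matroids express quotas and exclusions among the measurements.

\subsection{Our Results and Contributions}

\begin{theorem}\label{thm:main}
There is a randomized polynomial-time algorithm that, for any matroid $\M$ of rank $r\ge d$, returns with probability at least $1-2^{-n}$ a basis $S$ such that
\[
\det(V_SV_S^\top)\ \ge\ e^{-4d/3}\cdot\OPT .
\]
If a rational matrix representing $\M$ is part of the input, the guarantee improves to $e^{-d}\cdot\OPT$.
\end{theorem}

This lowers the base of the exponential from $e^2\approx7.39$ to $e^{4/3}\approx3.79$. The statement about represented matroids is essentially the argument of~\cite[Remark~1.4]{BLSX26} run with the inequality of~\cite{AO17}. We include it because our second theorem shows that it is optimal.

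\begin{theorem}\label{thm:hard}
For every $\eps>0$, given rational unit vectors in $\R^d$ divided into $d$ groups, it is NP-hard to distinguish between the following two cases.
\begin{itemize}
\item One can choose a vector from each group so that the chosen vectors are orthonormal.
\item Every set $S$ of $d$ vectors, from any groups, has $\det(V_SV_S^\top)\le e^{-(1-\eps)d}$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:hard}
For every sufficiently small $\eps>0$, it is NP-hard to approximate
\begin{enumerate}
\item[(a)] determinant maximization within $(e-\eps)^d$, for uniform matroids and for partition matroids;
\item[(b)] the volume of the largest simplex within $(\sqrt e-\eps)^d$;
\item[(c)] $D$-optimal design with $r=\rho d$ measurements within $\bigl(e(1-1/\rho)^{\rho-1}-\eps\bigr)^d$, for any fixed integer $\rho\ge2$.
\end{enumerate}
\end{corollary}

Part (a) matches Theorem~\ref{thm:main}, and part (b) matches~\cite{Nik15}. When repetitions are allowed, part (c) matches the factor $r^d(r-d)!/r!$ obtained by independent sampling~\cite{Nik15,SX18}. We do not know whether $e^d$ can be attained for all matroids.

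\paragraph{Technical Overview.}
We round a fractional point $x$ of the base polytope while tracking a potential, which is a logarithmic capacity minus an entropy term. Rounding along directions in which such a potential is convex, and finding these directions by counting dimensions, is the method of~\cite{BX26,BLSX26}. The face containing $x$ imposes one linear constraint for each of its connected components. When components can be as small as pairs, these constraints remove half of the dimensions, and a large regularizer is needed.

Our main idea is to postpone the rounding of small components. A component with at most six elements is representable, so it carries a distribution on bases that has the required marginals and a real stable generating polynomial. We replace the objective by its expectation under this distribution, an operation we call \emph{freezing}. The objective stays real stable, and an inequality of Anari and Oveis Gharan~\cite{AO17} shows that the potential does not drop (Lemma~\ref{lem:freeze}). The algorithm of~\cite{CL26} lets us evaluate the new objective.

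After freezing, the constraints remove at most one seventh of the dimensions. We bound the covariance matrix in two ways, through the polynomial and through its complement. Averaging the two bounds shows that an extra regularizer of total size $d/3$ is enough to give a convex direction (Lemma~\ref{lem:spectral}). The number seven comes from the Fano matroid, which is not the support of any real stable polynomial~\cite{Bra07}.

For the lower bound, we start with a set system that either contains an exact cover, or in which a subfamily of the relevant size covers at most about a $1/e$ fraction of the points exactly once. We replace each point by a block of coordinates, and each set by a random orthonormal basis of its coordinate subspace. The expected squared volume of a selection then equals the probability that certain random sets are disjoint, which is at most about $e^{-d}$. A gadget of constant size makes this bound hold for all selections simultaneously, so the reduction is deterministic.

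\subsection{Related Work}

\paragraph{Cardinality Constraints.} For $r=d$, Khachiyan~\cite{Kha95} obtained the factor $d^{O(d)}$ and Nikolov~\cite{Nik15} improved it to $e^{d+o(d)}$. Singh and Xie~\cite{SX18} obtained $e^d$ for every $r\ge d$. The lower bounds in~\cite{CMI13,DEFM15} are exponential but do not identify the base.

\paragraph{Matroid Constraints.} Convex programs based on stable and log-concave polynomials estimate the optimal value~\cite{NS16,AO17,SV17,AOV21,MNST20}. Exchange algorithms find a $d^{O(d)}$-approximate basis~\cite{BLPST22,BLPS22}. Algorithms with factor $e^{O(d)}$ were found first for partition matroids~\cite{BX26,SV26} and then in general~\cite{BLSX26}. Approximate counting of common bases is due to Chen and Liu~\cite{CL26} and to OpenAI~\cite{Ope26}. We use the weighted version in~\cite{CL26}.

\subsection{Organization}
Section~\ref{sec:prelim} sets up the relaxation and states the algorithm. Sections~\ref{sec:large} and~\ref{sec:small} analyze its two main steps, and Section~\ref{sec:hard} proves Theorem~\ref{thm:hard}. Appendix~\ref{app:main} completes the proof of Theorem~\ref{thm:main}. Appendix~\ref{app:hard} constructs the set system and proves Corollary~\ref{cor:hard}.

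\section{Preliminaries}\label{sec:prelim}

Logarithms are natural, and $H(t)=-t\log t-(1-t)\log(1-t)$. Products and exponentials of vectors are taken coordinatewise. We write $y^p=\prod_iy_i^{p_i}$, $y^T=\prod_{i\in T}y_i$ and $z(T)=\sum_{i\in T}z_i$.

\subsection{Stable Polynomials}
We call a polynomial \emph{stable} if its coefficients are nonnegative and it does not vanish when all variables have positive imaginary part. The following properties are standard~\cite{BBL09,Wag11,AOV21}.

\begin{fact}\label{fact:stable}
If $A_0,\ldots,A_n$ are positive semidefinite, then $\det(A_0+\sum_iy_iA_i)$ is stable or zero. The class of polynomials that are stable or zero is closed under products, positive scaling of variables, substitution of nonnegative constants, and the operators $\partial_i$ and $\partial_i+\partial_j$. A stable polynomial is log-concave on the positive orthant. If $\sum_{T\subseteq A}a_Ty^T$ is stable, then so is its complement $\sum_Ta_Ty^{A\setminus T}$. If $a_{00}+a_{10}w+a_{01}u+a_{11}wu$ is stable, then $a_{00}a_{11}\le a_{10}a_{01}$.
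\end{fact}

A distribution $\nu$ on sets is \emph{stable} if $\sum_S\nu(S)y^S$ is stable. For $G(y)=\sum_{T\subseteq A}a_Ty^T$ and $z\in\R^A$, let $\mu_z$ be the distribution with $\mu_z(T)\propto a_Te^{z(T)}$. The mean and covariance of a random set are those of its indicator vector. The logarithmic capacity of $G$ at $p\in[0,1]^A$ is
\[
\lcap_G(p)=\inf_{z\in\R^A}\bigl\{\log G(e^z)-\ip pz\bigr\}.
\]

\begin{lemma}\label{lem:cap}
Let $G$ be multiaffine and stable, with all $2^{|A|}$ coefficients in $[e^{-\Lambda},e^\Lambda]$.
\begin{enumerate}
\item[(a)] If $\mu$ has mean $p$, then $\lcap_G(p)\ge\log G(e^z)-\ip pz-\KL(\mu\|\mu_z)$, with equality when $\mu=\mu_z$.
\item[(b)] On $[0,1]^A$, the function $\lcap_G(p)-\sum_iH(p_i)$ takes values in $[-\Lambda,\Lambda]$ and is $2\Lambda$-Lipschitz in the $\ell_1$ norm.
\item[(c)] If $\mu_z$ has mean $q$ and covariance $C$, then $C\preceq\diag(q)$ and $C\preceq\diag(\one-q)$. This part needs no assumption on the size of the coefficients.
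\end{enumerate}
\end{lemma}
\begin{proof}
For (a), Jensen's inequality gives $\log G(e^{z'})\ge\log G(e^z)+\ip p{z'-z}-\KL(\mu\|\mu_z)$ for every $z'$. When $\mu=\mu_z$, equality holds at $z'=z$.

For (b), the bound on the values follows by comparing $G$ with $\prod_i(1+y_i)$. At an interior point $p$, the infimum is attained at the unique $z$ for which $\mu_z$ has mean $p$, and $\nabla\lcap_G(p)=-z$. Pairing each set $T\not\ni i$ with $T\cup\{i\}$ gives $|\log\frac{p_i}{1-p_i}-z_i|\le2\Lambda$. This bounds the partial derivatives. The bound extends to the boundary, since a finite, concave, upper semicontinuous function on a cube is continuous.

For (c), the Hessian of the concave function $y\mapsto\log G(ye^z)$ at $y=\one$ is $C-\diag(q)$. The same argument applied to the complement gives the second inequality.
\end{proof}

\begin{theorem}[Chen and Liu~\cite{CL26}]\label{thm:CL}
Let $a,b:2^U\to\R_{\ge0}$ be given by evaluation oracles, and suppose that their generating polynomials are log-concave on the positive orthant. Suppose we are given a set in the support of each, and a bound $R$ on the ratio of any two nonzero values of either. Then $\sum_Sa(S)b(U\setminus S)$ can be estimated within a factor $1\pm\xi$, with probability at least $3/4$, in time polynomial in $|U|$, $\log R$ and $1/\xi$.
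\end{theorem}

\subsection{Faces of the Base Polytope}
Let $\mathcal P(\M)$ be the base polytope of $\M$. We use two standard facts~\cite{Sch03,Oxl11}.

\begin{fact}\label{fact:face}
The smallest face of $\mathcal P(\M)$ containing $x$ is the base polytope of a matroid $\M_x$. Call the connected components of $\M_x$ the \emph{components of $x$}. The face is the product of their base polytopes, and it is parallel to the subspace $\{u:u(P)=0\text{ for every component }P\}$. Moving $x$ to the relative boundary of this face strictly refines the components. The components, an oracle for $\M_x$, and the longest feasible step in a given direction are computable in polynomial time.
\end{fact}

\begin{fact}\label{fact:six}
Every matroid with at most six elements is representable over $\Q$.
\end{fact}

\subsection{Convex Program}
Assume that $n\ge2$, that $\M$ has no loops, and, after scaling, that the $v_i$ are integral. We perturb the objective so that all its coefficients are positive. For a small rational $\eta>0$, put
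\[
L=\eta I_n+\eta^{-1}V_{[n]}^\top V_{[n]},\qquad g(y)=\det(I_n+\diag(y)L)=\sum_{T\subseteq[n]}\det(L_T)\,y^T,
\]
where $L_T$ denotes a principal submatrix. The polynomial $g=\det(L)\det(L^{-1}+\diag(y))$ is stable. For $|S|=r$,
\begin{equation}\label{eq:perturb}
\eta^dg(\one_S)=(1+\eta)^{r-d}\det\bigl(\eta(1+\eta)I_d+V_SV_S^\top\bigr).
\end{equation}
It therefore suffices to maximize $g(\one_S)$ over bases. Let $g^*$ be this maximum. We use the following relaxation, a variant of those in~\cite{AO17,BLSX26}:
\begin{equation}\label{eq:CP}\tag{CP}
\max\Bigl\{\lcap_g(p)+\sum_ip_i\log x_i\ :\ x\in\mathcal P(\M),\ \ 0\le p\le x,\ \ \sum_ip_i\le d+n\eta\Bigr\}.
\end{equation}

\begin{lemma}\label{lem:CP}
The objective of \eqref{eq:CP} is concave, and its maximum is at least $\log g^*$.
\end{lemma}
\begin{proof}
The objective is continuous, and for $p>0$ it equals
\[
\inf_z\{\log g(pe^z)-\ip pz\}-\sum_ip_i\log(p_i/x_i).
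\]
The first term is an infimum of concave functions of $p$, and relative entropy is jointly convex.

Let $S$ be an optimal basis and $x=\one_S$. Let $p$ be the mean of a random $T\subseteq S$ drawn with probability proportional to $\det(L_T)$. Jensen's inequality gives $g(e^z)\ge g^*e^{\ip pz}$ for all $z$. Moreover $\sum_ip_i=\tr\bigl(L_S(I+L_S)^{-1}\bigr)\le d+n\eta$, because at most $d$ eigenvalues of $L_S$ differ from $\eta$.
\end{proof}

\subsection{Algorithm}
We start from a nearly optimal solution of \eqref{eq:CP} with $p>0$, and set $\tau_i=p_i/x_i\in(0,1]$. The vector $\tau$ stays fixed, and whenever $x$ changes we keep $p=\tau x$. This is what makes the loss depend on $d$ rather than $r$.

The algorithm maintains a set $A$ of active elements, which is a union of components of $x$. Every other component $P$ is frozen and carries a stable distribution $\nu_P$ on its bases. Let $\nu$ be the product of these distributions. The current objective is the polynomial
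\[
G(y)=\E_{S\sim\nu}\ g(\one_S,y),\qquad y\in\R^A,
\]
where $\one_S$ is substituted for the frozen variables. The potential is
\begin{equation}\label{eq:potential}
\Psi_G(p)=\lcap_G(p)-\sum_{i\in A}\Bigl(H(p_i)-\frac{H(\tau_i)}{\tau_i}\,p_i+\chi(p_i)\Bigr),\qquad \chi(t)=\frac{t(1-t)(2+t)}6,
\end{equation}
for $p\in[0,1]^A$. On $[0,1]$ we have $0\le\chi(t)\le t/3$ and $-\chi''(t)=\frac13+t$.

\begin{algorithm}[H]
\caption{Rounding with frozen components}\label{alg}
\begin{algorithmic}
\State Solve \eqref{eq:CP}; set $A\gets[n]$ and $G\gets g$
\While{$A\ne\emptyset$}
\If{some component $P\subseteq A$ has at most six elements}
\State \textbf{Freeze:} find a stable $\nu_P$ with mean close to $x_P$; update $G$; set $A\gets A\setminus P$
\ElsIf{some $i\in A$ has $x_i\notin[\delta,1-\delta]$}
\State \textbf{Clean up:} move $x$ by at most $\delta$ per coordinate to a smaller face
\Else
\State \textbf{Move:} take a short step within the face, in a direction of convexity of $\Psi_G$
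\EndIf
\EndWhile
\State Return a basis in the support of $\nu$, chosen by conditional expectations
\end{algorithmic}
\end{algorithm}

Appendix~\ref{app:main} specifies $\delta$, the step length and the numerical accuracies.

\section{Large Components and Existence of a Convex Direction}\label{sec:large}

In this section $G$ is multiaffine and stable with positive coefficients. Suppose that $\mu_z$ has mean $q\in[\beta,1-\beta]^A$ and covariance $C$. Define
\[
\psi(t)=\tfrac13+t,\qquad \sigma(t)=\frac{-1}{(H+\chi)''(t)}=\frac{t(1-t)}{1+\psi(t)\,t(1-t)},\qquad \Sigma=\diag(\sigma(q_i)).
\]
We first show that $C-\Sigma$ is positive on a large subspace, and then that each vector of this subspace gives a convex direction.

\begin{lemma}\label{lem:spectral}
There is an absolute constant $c_0>0$ and a subspace of $\R^A$ of dimension greater than $|A|/7$ on which $w^\top(C-\Sigma)w\ge c_0\beta^2\|w\|^2$.
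\end{lemma}
\begin{proof}
Let $D_1=\diag(q)-\Sigma$ and $D_2=\diag(\one-q)-\Sigma$. Since $\sigma(t)\le t(1-t)$, both are at least $\beta^2I$. By Lemma~\ref{lem:cap}(c), the matrices $B_j=D_j^{-1/2}(C-\Sigma)D_j^{-1/2}$ satisfy $B_j\preceq I$. Since $C_{ii}=q_i(1-q_i)$, the $i$-th diagonal entry of $B_j$ is $\rho_j(q_i)$, where
\[
\rho_1(t)=\frac{\psi(t)(1-t)^2}{1+\psi(t)(1-t)}=\frac{(1+3t)(1-t)^2}{4+2t-3t^2},\qquad
\rho_2(t)=\frac{\psi(t)\,t^2}{1+\psi(t)\,t}=\frac{(1+3t)\,t^2}{3+t+3t^2}.
\]
Multiplying $21\rho_1+14\rho_2-5$ by $(4+2t-3t^2)(3+t+3t^2)$ gives
\begin{multline*}
3+34t-200t^2+328t^3-165t^4+63t^5\\
=3(1-t)+t\bigl[(5t-2)^2(2t^2-5t+9)+(13t^4-5t^2+1)\bigr].
\end{multline*}
This is positive on $[0,1]$, because $2t^2-5t+9$ and $13t^4-5t^2+1$ have no real roots. By compactness, there is $c_0>0$ such that $\frac35\rho_1+\frac25\rho_2\ge\frac17+2c_0$ on $[0,1]$.

Hence $\tr B_j\ge(\frac17+2c_0)|A|$ for some $j\in\{1,2\}$. If $k$ eigenvalues of this $B_j$ exceed $c_0$, then $\tr B_j\le k+c_0|A|$, so $k>|A|/7$. Apply $D_j^{-1/2}$ to the span of the corresponding eigenvectors. On the resulting subspace, $w^\top(C-\Sigma)w\ge c_0\,w^\top D_jw\ge c_0\beta^2\|w\|^2$.
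\end{proof}

\begin{lemma}\label{lem:step}
If $\|w\|\le1$ and $|t|\le\beta/(2n)$, then
\[
\Psi_G(q+tCw)\ \ge\ \Psi_G(q)+t\ip{\nabla\Psi_G(q)}{Cw}+\frac{t^2}2\,w^\top(C-\Sigma)w-O\bigl(n^2|t|^3/\beta^2\bigr).
\]
\end{lemma}
\begin{proof}
Put $u=Cw$. Since $C\preceq I$, we have $\|u\|\le1$. Let $X(T)=\ip w{\one_T-q}$, so that $|X|\le\sqrt n$. The distribution $\mu=(1+tX)\mu_z$ has mean $q+tu$, and
\[
\KL(\mu\|\mu_z)=\E_{\mu_z}\bigl[(1+tX)\log(1+tX)\bigr]=\tfrac{t^2}2\,w^\top Cw+O(n^{3/2}|t|^3).
\]
By Lemma~\ref{lem:cap}(a), $\lcap_G(q+tu)\ge\lcap_G(q)-t\ip zu-\KL(\mu\|\mu_z)$, and here $-z=\nabla\lcap_G(q)$.

The Taylor expansion of the remaining part of $\Psi_G$ has second-order term $\frac{t^2}2u^\top\Sigma^{-1}u$ and remainder $O(|t|^3/\beta^2)$. Finally, $u^\top\Sigma^{-1}u\ge2w^\top u-w^\top\Sigma w$, which gives
\[
u^\top\Sigma^{-1}u-w^\top Cw\ \ge\ w^\top(C-\Sigma)w.\qedhere
\]
\end{proof}

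\section{Small Components Cost Nothing}\label{sec:small}

The next lemma adapts the capacity inequality of Anari and Oveis Gharan~\cite{AO17} to our potential. The elimination of variables in pairs is their argument.

\begin{lemma}\label{lem:freeze}
Let $G$ be multiaffine and stable in the variables $A$, with positive coefficients. Let $x\in[0,1]^A$ and $p=\tau x$. Suppose that $P\subseteq A$ and that $\nu_P$ is a stable distribution on subsets of $P$ with mean $x_P$. Then $G'(y)=\E_{S\sim\nu_P}G(\one_S,y)$ is stable, and
\[
\Psi_{G'}(p_{A\setminus P})\ \ge\ \Psi_G(p)+\sum_{i\in P}\chi(p_i).
\]
\end{lemma}
\begin{proof}
We use the weighted AM--GM inequality in the form $\inf_{w>0}(1+w)/w^b=e^{H(b)}$ for $b\in[0,1]$.

First consider a stable polynomial $f=a_{00}+a_{10}w+a_{01}u+a_{11}wu$. We claim that
\begin{equation}\label{eq:bivariate}
a_{10}+a_{01}\ \ge\ e^{-H(b)}\inf_{w,u>0}\frac{f(w,u)}{w^bu^{1-b}}.
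\end{equation}
The only property we need is $a_{00}a_{11}\le a_{10}a_{01}$. By increasing $a_{10},a_{01}$ slightly and taking a limit, we may assume that they are positive. We may then increase $a_{00}$ and $a_{11}$ until $a_{00}a_{11}=a_{10}a_{01}$. Now $f=a_{00}(1+a_{10}w/a_{00})(1+a_{01}u/a_{00})$, so the infimum equals $a_{10}^ba_{01}^{1-b}e^{2H(b)}$. This is at most $(a_{10}+a_{01})e^{H(b)}$, which proves the claim.

Introduce variables $w_i,u_i$ for $i\in P$, and let
\begin{equation}\label{eq:transform}
\widetilde G(w,y)=\sum_{S\subseteq P}G(\one_S,y)\,w^S=G\Bigl(\frac w{\one+w},\,y\Bigr)\prod_{i\in P}(1+w_i),\qquad h(u)=\sum_{S\subseteq P}\nu_P(S)\,u^{P\setminus S}.
\end{equation}
The polynomial $\widetilde G$ is stable because $w\mapsto w/(1+w)$ preserves the upper half-plane, and $h$ is stable by Fact~\ref{fact:stable}. For each $i\in P$ in turn, apply $\partial_{w_i}+\partial_{u_i}$ to $\widetilde Gh$ and then set $w_i=u_i=0$. The result is $G'$. Thus $G'$ and all the intermediate polynomials are stable.

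Fix $y>0$ and put $K=e^{\lcap_G(p)}y^{p_{A\setminus P}}$. Let $b_i=(x_i-p_i)/(1-p_i)$, with $b_i=0$ if $p_i=1$. For positive $w$, the definition of capacity and AM--GM give
\[
\widetilde G(w,y)\ \ge\ K\prod_{i\in P}w_i^{p_i}(1+w_i)^{1-p_i}\ \ge\ K\prod_{i\in P}w_i^{x_i}\,e^{(1-p_i)H(b_i)}.
\]
Jensen's inequality gives $h(u)\ge\prod_{i\in P}u_i^{1-x_i}$. When we eliminate the pair $(w_i,u_i)$, we apply \eqref{eq:bivariate} with $b=x_i$, for every positive value of the other variables. This yields
\[
G'(y)\ \ge\ K\exp\sum_{i\in P}\bigl((1-p_i)H(b_i)-H(x_i)\bigr).
\]
The entropy of the probability vector $(p_i,\,x_i-p_i,\,1-x_i)$ equals both $H(p_i)+(1-p_i)H(b_i)$ and $H(x_i)+x_iH(\tau_i)$. Therefore
\[
\lcap_{G'}(p_{A\setminus P})\ \ge\ \lcap_G(p)-\sum_{i\in P}\bigl(H(p_i)-x_iH(\tau_i)\bigr).
\]
Since $x_i=p_i/\tau_i$, this is the required inequality.
\end{proof}

\section{Hardness of Approximation}\label{sec:hard}

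We reduce from the following gap problem. It is a form of the hardness of exact hitting set studied by Guruswami and Trevisan~\cite{GT05}, and it comes from Feige's partition systems~\cite{Fei98}. Appendix~\ref{app:hard} proves the version we need.

\begin{lemma}\label{lem:cover}
For every $\theta\in(0,1)$ there are constants $s,\Delta$ with the following property. Consider a family $\F$ of $s$-element subsets of a set $U$, divided into $|U|/s$ classes, with each point of $U$ in at most $\Delta$ sets. It is NP-hard to distinguish between the following cases.
\begin{itemize}
\item[] \textsc{Yes:} Some choice of one set from each class partitions $U$.
\item[] \textsc{No:} Every $\G\subseteq\F$ covers at most $(1/e+\theta)|U|+\theta s|\G|$ points exactly once.
\end{itemize}
\end{lemma}

Let $m$ be a large constant, and put $D=sm$ and $d=|U|m$. Index the coordinates of $\R^d$ by $U\times[m]$. For $A\in\F$, fix an order on $A$, and let $J_A$ be the $d\times D$ matrix that identifies $\R^{[s]\times[m]}$ with the coordinates $A\times[m]$. Given matrices $O_A\in SO(D)$, our vectors are the columns of the matrices $J_AO_A$, $A\in\F$. For a set $S$ of these vectors,
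\begin{equation}\label{eq:MS}
M_S:=V_SV_S^\top=\sum_{A\in\F}J_AO_AZ_AO_A^\top J_A^\top,
\end{equation}
where $Z_A$ is the diagonal $0/1$ matrix that marks the chosen columns. In particular, $0\preceq M_S\preceq\Delta I$.

\begin{lemma}\label{lem:random}
In the \textsc{No} case, let the $O_A$ be independent and Haar distributed. If $m$ is large enough in terms of $\theta$ and $\Delta$, then every fixed set $S$ of $d$ columns satisfies
\[
\E\log\det(\theta^2I+M_S)\le(-1+11\theta)\,d .
\]
\end{lemma}
\begin{proof}
Let $T\subseteq S$ contain $t_A$ columns of $J_AO_A$. We first show that
\begin{equation}\label{eq:disjoint}
\E\det(V_T^\top V_T)=\Pr[\text{the sets $R_A$, $A\in\F$, are pairwise disjoint}],
\end{equation}
where the $R_A$ are independent, uniformly random $t_A$-subsets of $A\times[m]$.

The left side does not depend on the signs of the columns, so we may take $O_A$ to be Haar distributed on the full orthogonal group. Write the exterior product of the columns chosen from $J_AO_A$ as $\sum_R\xi_{A,R}\,e_R$, where $R$ ranges over $t_A$-subsets of $A\times[m]$ and $e_R$ is the exterior product of the corresponding standard basis vectors. This is a unit vector, and its law is invariant under signed permutations of the coordinates. Hence $\E[\xi_{A,R}\,\xi_{A,R'}]$ equals $\binom D{t_A}^{-1}$ if $R=R'$, and $0$ otherwise. The quantity $\det(V_T^\top V_T)$ is the squared norm of the exterior product of these vectors over all $A$. Expanding it gives \eqref{eq:disjoint}.

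Next, let $R'_A$ contain each element of $A\times[m]$ independently with probability $t_A/D$. The most likely size of $R'_A$ is $t_A$, so this size has probability at least $1/(D+1)$. Conditioned on it, $R'_A$ has the law of $R_A$. Let $Y_c$ be the number of sets $R'_A$ that contain the coordinate $c$. The variables $Y_c$ are independent.

The average of $\Pr[Y_c=1]$ over $c$ is the expected fraction of $U$ covered exactly once by a random subfamily that contains each $A$ independently with probability $t_A/D$. By the \textsc{No} condition, this average is at most $1/e+\theta+\theta|T|/d\le1/e+2\theta$.

If the $R'_A$ are disjoint and have the sizes $t_A$, then $|T|$ of the $Y_c$ equal $1$ and the others equal $0$. Using independence and then AM--GM, we get
\[
\theta^{d-|T|}\,\E\det(V_T^\top V_T)\le(D+1)^{|\F|}\prod_c\bigl(\theta\Pr[Y_c=0]+\Pr[Y_c=1]\bigr)\le(D+1)^{|\F|}(1/e+3\theta)^d .
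\]
Since $V_S$ is square, $\det(\theta^2I+M_S)=\sum_{T\subseteq S}\theta^{2(d-|T|)}\det(V_T^\top V_T)$. Summing over $T$ gives
\[
\E\det(\theta^2I+M_S)\le(D+1)^{|\F|}(1+\theta)^d(1/e+3\theta)^d .
\]
Finally $|\F|\le\Delta d/D$, so $(D+1)^{|\F|}\le e^{\theta d}$ for large $m$. The lemma follows from Jensen's inequality and $2+3e<11$.
\end{proof}

\begin{lemma}\label{lem:gadget}
For a suitable constant $m$, one can compute in deterministic polynomial time rational matrices $O_A\in SO(D)$ such that, in the \textsc{No} case, $\det M_S\le e^{(-1+14\theta)d}$ for all $S$ of size $d$.
\end{lemma}
\begin{proof}
Choose a polynomial $f(t)=\sum_{j=0}^Kf_jt^j$, with $K\ge1$, that is within $\theta$ of $\log(\theta^2+t)$ on $[0,\Delta]$. By \eqref{eq:MS}, for $j\ge1$,
\begin{equation}\label{eq:walks}
\tr M_S^j=\sum_{A_1,\ldots,A_j}\tr\prod_{l=1}^j\bigl(O_{A_l}Z_{A_l}O_{A_l}^\top\,J_{A_l}^\top J_{A_{l+1}}\bigr),\qquad A_{j+1}=A_1 .
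\end{equation}
A term vanishes unless consecutive sets intersect. We keep only the terms in which they do, and there are at most $|\F|(s\Delta)^j$ of these.

The intersection graph of $\F$ has bounded degree. Color it greedily with a constant number $Q$ of colors, so that distinct sets at distance at most $K$ receive different colors. We will use one matrix $O_c$ for all sets of color $c$. Within each term that we kept, distinct sets have distinct colors. So if $O_1,\ldots,O_Q$ are independent and Haar distributed, each term has the same expectation as in the model of Lemma~\ref{lem:random}.

Each term has the form $\tr\prod_{l=1}^j\bigl(O_{c_l}Z_lO_{c_l}^\top(B_l\otimes I_m)\bigr)$. Here $j\le K$, each $Z_l$ is a diagonal $0/1$ matrix, and each $B_l$ is an $s\times s$ partial permutation matrix. There are $2^{O(m)}$ such expressions, and this list does not depend on the instance. Each expression is a $2K\sqrt D$-Lipschitz function of $(O_1,\ldots,O_Q)$ in the Frobenius norm.

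A $\lambda$-Lipschitz function on $SO(D)^Q$ deviates from its mean by $t$ or more with probability at most $2\exp(-\Omega(Dt^2/\lambda^2))$~\cite[Theorem~5.17]{Mec19}. Fix a constant $\zeta>0$ such that $\zeta\Delta\sum_j|f_j|(s\Delta)^j\le\theta$. An expression deviates from its mean by $\zeta m$ or more with probability $e^{-\Omega(m^2)}$. For a large enough constant $m$, a union bound gives matrices for which all deviations are less than $\zeta m$. Rational points are dense in $SO(D)$, so these matrices can be taken rational. They depend only on $\theta$, and we build them into the reduction.

For these matrices and every $S$, the value $\tr f(M_S)$ is within $\theta d$ of its mean in the model of Lemma~\ref{lem:random}, because $m|\F|\le\Delta d$. That mean is at most $(-1+12\theta)d$. Therefore
\[
\log\det(\theta^2I+M_S)\le\tr f(M_S)+\theta d\le(-1+14\theta)d.\qedhere
\]
\end{proof}

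\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Assume $\eps<1$, and use Lemmas~\ref{lem:cover} and~\ref{lem:gadget} with $\theta=\eps/14$. For each class of $\F$ and each $j\in[D]$, form a group from the $j$-th columns of the matrices $J_AO_A$ with $A$ in that class. There are $D|U|/s=d$ groups. In the \textsc{Yes} case, the columns belonging to the sets of the partition are orthonormal, and they contain one vector from each group. In the \textsc{No} case, Lemma~\ref{lem:gadget} applies.
\end{proof}

\appendix
\section{Proof of Theorem~\ref{thm:main}}\label{app:main}

Throughout, ``polynomial'' refers to the input length. Let $\eps$ be a sufficiently small constant multiple of $1/n$. By \eqref{eq:perturb}, we can choose $\eta\le\eps/n$ with polynomially many bits so that every basis $S$ satisfies
\begin{equation}\label{eq:eta}
0\le\eta^dg(\one_S)-\det(V_SV_S^\top)\le e^{-2d}/(4n).
\end{equation}

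\paragraph{The starting point.}
Let $x^0$ be an average of $n$ bases that together cover $[n]$, and let $p^0=x^0/n$. Shrink the feasible region of \eqref{eq:CP} towards $(p^0,x^0)$ by an inverse polynomial amount. By concavity and Lemma~\ref{lem:cap}(b), we can do this while losing at most $\eps$ in the optimal value.

On the smaller region, every $p_i$ and $1-p_i$ is at least inverse polynomial. The objective therefore has a polynomial Lipschitz constant, and the minimizer $z$ in the definition of $\lcap_g$ has polynomial norm. The ellipsoid method finds a point $(p,x)$ in this region with value at least $\log g^*-2\eps$. Every $\tau_i$ is at least inverse polynomial.

We have $H(t)\le t\log(1/t)+t-t^2/2$ and $H(\tau_i)/\tau_i\ge\log(x_i/p_i)$. Also, $\sum_ip_i\le d+\eps$ and $1\le d\le n$ imply, by Cauchy--Schwarz, that $\sum_i(p_i-p_i^2/2)\le d+\eps-\frac1{2n}$. Hence the starting point satisfies
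\begin{equation}\label{eq:start}
\Psi_g(p)+\sum_i\chi(p_i)\ \ge\ \log g^*-d+\frac1{2n}-3\eps,\qquad \sum_i\chi(p_i)\le\frac{d+\eps}3 .
\end{equation}

In every polynomial $G$ that occurs, the coefficient of $y^T$ lies between $\det(L_T)$ and $g(\one)$. So Lemma~\ref{lem:cap} applies throughout with a single polynomially bounded $\Lambda$, which we take to be at least $\max_i\log(e/\tau_i)$. Since $H(\tau_i)/\tau_i\le\Lambda$ and $|H(a)-H(b)|\le2\sqrt{|a-b|}$, we obtain
\begin{equation}\label{eq:continuity}
|\Psi_G(p)|=O(n\Lambda),\qquad |\Psi_G(p)-\Psi_G(p')|=O\bigl(n\Lambda\|p-p'\|_\infty^{1/2}\bigr).
\end{equation}
Choose an inverse polynomial $\delta$ so that a change of at most $\delta$ per coordinate changes $\Psi_G$ by at most $\eps/n$.

\paragraph{Two subroutines.}
First, we can estimate $G(y)$ for any rational $y\ge0$. Apply Theorem~\ref{thm:CL} on $U=[n]\setminus A$ with $a(S)=g(\one_S,y)$ and $b(U\setminus S)=\nu(S)$. Both generating polynomials are stable, as in \eqref{eq:transform}, and hence log-concave. Taking medians makes the failure probability exponentially small, so we assume that all estimates succeed. Setting one or two coordinates of $e^z$ to zero gives the probabilities that $T\sim\mu_z$ avoids those coordinates. We can thus estimate the mean and covariance of $\mu_z$ to any inverse polynomial accuracy.

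Second, given $p$ and an inverse polynomial $\xi$, we can find $z$ such that the mean of $\mu_z$ is within $\xi$ of $p$. The function $\log G(e^z)-\ip pz$ is at most $\Lambda+n$ at $z=0$ and at least $-\Lambda$ everywhere. Its gradient is the difference between the mean and $p$, and its Hessian is at most $I$. Gradient descent with gradients accurate to $\xi/4$ therefore succeeds in $O((\Lambda+n)/\xi^2)$ steps. We round so that $e^z$ is rational.

The second subroutine also applies to $\det(W\diag(y)W^\top)$, where $W$ is a rational matrix of full row rank, for any target in the base polytope of the matroid represented by $W$. Jensen's inequality supplies the required lower bound on the function. The result is a stable distribution on the bases of this matroid whose mean is within $\delta$ of the target.

\paragraph{Freeze.}
Represent the component by Fact~\ref{fact:six}, using a finite table. Find a stable $\nu_P$ whose mean is within $\delta$ of $x_P$, and apply Lemma~\ref{lem:freeze} with this mean in place of $x_P$. The new polynomial is stable, and the potential drops by at most $\eps/n$.

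\paragraph{Clean up.}
Choose $j\ne i$ in the component of $i$. Move $x_i$ towards its nearest integer and $x_j$ by the opposite amount, until $x$ reaches the boundary of its face. This takes a step of at most $\delta$. The number of components increases, and the potential drops by at most $\eps/n$.

\paragraph{Move.}
Put $\beta=\frac12\delta\min_i\tau_i$, so that the active coordinates of $p$ lie in $[2\beta,1-2\beta]$. Let $t_0$ be a sufficiently small constant multiple of $\beta^4/n^2$. Let $\xi$ be an inverse polynomial that is sufficiently small in terms of $\beta$, $t_0$, $\eps$, $n$ and $\Lambda$. Find $z$ such that the mean $q$ of $\mu_z$ is within $\xi$ of $p_A$. Then find a rational symmetric matrix $\widetilde C$ within $\xi$ of the covariance $C$ in operator norm.

All active components have at least seven elements. Therefore the subspace
\[
\mathcal W=\Bigl\{w\in\R^A:\ \sum_{i\in P}(\widetilde Cw)_i/\tau_i=0\ \text{ for every component }P\subseteq A\Bigr\}
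\]
has codimension at most $|A|/7$, and it meets the subspace of Lemma~\ref{lem:spectral} in a nonzero vector. An approximate eigenvector computation on $\mathcal W$ gives a rational $w\in\mathcal W$ with $\|w\|\le1$ and $w^\top(C-\Sigma)w\ge c_0\beta^2/2$.

The gradient $\nabla\Psi_G(q)$ is an explicit function of $z$ and $q$, and its entries are $O(\Lambda)$. We can therefore choose the sign of $w$ so that $\ip{\nabla\Psi_G(q)}{Cw}\ge-O(n\Lambda\xi/\beta)$.

Replace $x_i$ by $x_i+t(\widetilde Cw)_i/\tau_i$ for $i\in A$, with the largest $t\le t_0$ that keeps $x$ in its face. This direction is feasible by Fact~\ref{fact:face}. By Lemma~\ref{lem:step} and \eqref{eq:continuity}, the potential increases by at least
\[
c_0\beta^2t^2/8-O\bigl(n\Lambda\sqrt\xi/\beta\bigr).
\]
If $t=t_0$, this is at least $c_0\beta^2t_0^2/16$. If $t<t_0$, the number of components increases and the potential drops by at most $\eps/n$.

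\paragraph{The guarantee.}
At most $n$ steps freeze a component, and at most $n$ steps increase the number of components. Every other step raises the potential by an inverse polynomial amount. By \eqref{eq:continuity}, the loop ends after polynomially many steps. Each step adds polynomially many bits to the common denominator of $x$.

The total loss in potential is at most $2\eps$. When $A=\emptyset$, the potential equals $\log\E_{S\sim\nu}\,g(\one_S)$. So \eqref{eq:start} gives, with $\alpha=4/3$,
\begin{equation}\label{eq:end}
\log\E_{S\sim\nu}\,g(\one_S)\ \ge\ \log g^*-\alpha d+\frac1{2n}-O(\eps).
\end{equation}
The distribution $\nu$ is stable, and it is supported on bases of $\M$ by Fact~\ref{fact:face}. If a representation of $\M$ is given, we skip the loop and freeze $P=[n]$ at once. Lemma~\ref{lem:freeze} and the first inequality in \eqref{eq:start} then give \eqref{eq:end} with $\alpha=1$.

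We finish by conditional expectations, as in~\cite[Remark~1.4]{BLSX26}. For $i=1,\ldots,n$, condition $\nu$ on whichever of the possible events $i\in S$ and $i\notin S$ has the larger estimated expectation of $g(\one_S)$. Conditioning preserves stability, so Theorem~\ref{thm:CL} provides estimates with relative error $\eps/n$. The resulting basis satisfies $g(\one_S)\ge(1+\frac1{4n})e^{-\alpha d}g^*$.

If $\OPT=0$, there is nothing to prove. Otherwise $\OPT\ge1$, and \eqref{eq:eta} gives $\det(V_SV_S^\top)\ge e^{-\alpha d}\,\OPT$. \qed

\section{Omitted Proofs from Section~\ref{sec:hard}}\label{app:hard}

A \emph{label cover} instance consists of a biregular bipartite graph on $X\cup Y$ with degrees $D_X,D_Y$, alphabets $\Gamma_X,\Gamma_Y$, and a map $\pi_{uw}:\Gamma_X\to\Gamma_Y$ for each edge $uw$. A labeling satisfies the edge $uw$ if $\pi_{uw}$ sends the label of $u$ to the label of $w$. For every $\gamma>0$, it is NP-hard to distinguish fully satisfiable instances from those in which no labeling satisfies more than a $\gamma$ fraction of the edges. This holds with degrees and alphabets that depend only on $\gamma$~\cite{Raz98,Fei98}.

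\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Choose $k\ge2$ with $(1-1/k)^{k-1}\le1/e+\theta/2$. Put $\ell=k/\theta$ and $\gamma=\theta/(2k^2\ell^2)$. Given a label cover instance, let $U$ consist of the tuples $(w,u_1,\ldots,u_k,\omega)$, where $w\in Y$, each $u_j$ is a neighbor of $w$, and $\omega$ is a map $\Gamma_Y\to[k]$.

For $u\in X$ and $a\in\Gamma_X$, let $A_{u,a}$ contain the tuples for which some $j$ satisfies $u_j=u$ and $\omega(\pi_{uw}(a))=j$. The sets with a common $u$ form a class. Each set has size $s=D_XD_Y^{k-1}k^{|\Gamma_Y|}$, we have $|U|=s|X|$, and each point lies in at most $\Delta=k|\Gamma_X|$ sets.

Suppose that a labeling satisfies every edge, and select the set $A_{u,a}$ whenever $u$ has label $a$. If $w$ has label $b$, then the tuple $(w,u_1,\ldots,u_k,\omega)$ lies in the selected set of the vertex $u_{\omega(b)}$ and in no other. So the selected sets partition $U$.

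Now suppose that no labeling satisfies more than a $\gamma$ fraction of the edges. Given $\G$, let $L(u)=\{a:A_{u,a}\in\G\}$. Take a uniformly random tuple and put $R_j=\pi_{u_jw}(L(u_j))$. We consider three cases.

First, each $u_j$ is uniform on $X$. By Markov's inequality, some $|L(u_j)|$ exceeds $\ell$ with probability at most $k|\G|/(\ell|X|)=\theta s|\G|/|U|$.

Second, fix $j\ne j'$. Let $\kappa$ be the probability that $L(u_j)$ and $L(u_{j'})$ both have size at most $\ell$ and that $R_j\cap R_{j'}\ne\emptyset$. Label each $u$ by a random element of $L(u)$. Independently, label each $w$ by projecting a random element of the list of a random neighbor. Use arbitrary labels when a list is empty. In expectation, this labeling satisfies at least a $\kappa/\ell^2$ fraction of the edges, so $\kappa\le\ell^2\gamma$. The total over all pairs $j,j'$ is at most $\theta/2$.

In the remaining case the sets $R_j$ are pairwise disjoint. In particular, the $u_j$ with nonempty lists are distinct. Condition on $w,u_1,\ldots,u_k$ and let $N=\sum_j|R_j|$. The $N$ events $\{\omega(b)=j\}$, for $j\in[k]$ and $b\in R_j$, are independent and have probability $1/k$ each. If the tuple is covered exactly once, then exactly one of them occurs. This has probability
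\[
\frac Nk\Bigl(1-\frac1k\Bigr)^{N-1}\le\Bigl(1-\frac1k\Bigr)^{k-1}\le\frac1e+\frac\theta2 .
\]
Adding the three contributions gives the \textsc{No} condition.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hard}]
Use the vectors of Theorem~\ref{thm:hard} with a sufficiently small parameter $\eps'$. Part (a) is immediate.

For (b), add the origin to the vectors. Some largest simplex has all its vertices among these points. In the first case of the theorem, its volume is at least $1/d!$. In the second case, cofactor expansion bounds its volume by $(d+1)e^{-(1-\eps')d/2}/d!$.

For (c), take $\rho$ copies of each vector. In the first case, some $\rho d$ vectors have value $\rho^d$. In the second case, with or without repetitions, the Cauchy--Binet formula bounds every value by
\[
\binom{\rho d}{d}e^{-(1-\eps')d}\ \le\ \rho^d\Bigl(1-\frac1\rho\Bigr)^{-(\rho-1)d}e^{-(1-\eps')d}.\qedhere
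\]
\end{proof}

\end{document}
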